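\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\hsp}{\mathrm{sp}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{The signature and the Hodge numbers of Milnor fibres in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
Durfee's inequality for the signature of the Milnor fibre holds for isolated hypersurface
singularities of dimension two. We show that its analogue fails in every even dimension
$\geq 16$, and that the central Hodge numbers of a Milnor fibre can occur in any prescribed
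order. More generally, oscillating invariants of the singularity spectrum obey no homogeneous
linear inequalities, except possibly those which only involve the eigenvalues of the monodromy.
The examples come from a formula for the spectrum of singularities built from nodal hypersurfaces.
\end{abstract}

\section*{Introduction}
Let $f:(\C^{n+1},0)\to(\C,0)$ be a holomorphic germ with an isolated critical point. We call $f$
a \emph{singularity of dimension $n$}, we denote its Milnor fibre by $X_f$, and we write
\begin{eqnarray*}
\mu & = & \dim \tilde{H}^n(X_f,\C) \\
s_p & = & \dim \mathrm{Gr}_F^p\tilde{H}^n(X_f,\C) \\
\sigma & = & \mbox{the signature of the intersection form of } X_f \quad (n \mbox{ even}).
\end{eqnarray*}
We ask which inequalities between such invariants hold for all singularities.

For surfaces the picture is well known. Durfee \cite{Du78} conjectured that $\sigma\leq 0$.
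This fails for smoothings of arbitrary normal surface singularities \cite{W81}, and $\sigma$ is
not semicontinuous \cite{KeN}, but Koll\'ar and N\'emethi \cite{KoN} proved that $\sigma<0$ for
hypersurfaces. Their estimate also gives $s_1>s_0+s_2$.

In higher dimensions the model is the Fermat singularity of large degree. Its Hodge numbers are
asymptotically proportional to the Eulerian numbers, which increase towards the middle, and its
signature has the sign $(-1)^{n/2}$ of the ordinary double point. K.~Saito \cite{Sa83} proposed
to compare all singularities with this model. The resulting conjectures bound the tails of the
spectrum. They include $(n+1)!\,s_n<\mu$ for $n\geq 2$, for which Du has proposed a proof (see
\cite{Y}), and the higher Durfee--Saito conjectures of Eriksson and Freixas i Montplet \cite{EF}.
Hertling's conjectural bound for the variance \cite{H} was recently disproved \cite{BKL}.
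As far as we know, it has remained open whether the sign of the signature and the unimodality of
the Hodge numbers persist in all dimensions.

In this paper we show that neither does. Let $T_d$ be the Chebyshev polynomial of degree $d=10e$.
For large $e$ the singularity of dimension $16$ given by
$$
\sum_{i=1}^{6}u^dT_d(x_i/u)+\sum_{i=1}^{8}v^dT_d(y_i/v)+u^{15e}+u^{6e}v^{6e}+v^{15e}+z^2
$$
has a signature of the wrong sign, by a fixed proportion of $\mu$. Adding squares gives examples
in all even dimensions $\geq 16$ (Theorem \ref{signature}). Moreover, for any $r$ the numbers
$s_{n/2},\ldots,s_{n/2+r}$ occur in every possible order once $n$ is large (Theorem \ref{hodge}).

There is a general result behind these statements. Sum a function $\phi$ over the spectral numbers
of $f$, measured from their centre. The signature essentially corresponds to a periodic $\phi$ of
mean zero, and a difference of Hodge numbers to a compactly supported $\phi$ of integral zero.
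Theorem \ref{main} says that finitely many such invariants take values in a dense set of
directions, provided that no linear combination of the functions has period one. A function of
period one only sees the eigenvalues of the monodromy.

Our tool is a formula for the spectrum of $h(x,t)+g(t,y)$, where $h$ defines a nodal hypersurface
and $g$ is arbitrary (Theorem \ref{formula}). We apply it twice, to Chmutov's hypersurfaces.
The spectrum then consists of broad bell-shaped parts and a narrow part with a \emph{negative}
coefficient, and an oscillating function hardly sees the former.

We were led to these questions by Steenbrink's paper \cite{Ste06}, where the concentration of the
spectrum near its centre restricts the singularities whose Tjurina number equals $s_{n-1}$.

\section{The spectrum as a measure}
We collect the known results which we need.

The spectrum of a singularity of dimension $n$ consists of $\mu$ rational numbers in $(-1,n)$,
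placed symmetrically around $(n-1)/2$; see \cite{Ste77,Ste89}. \emph{We always subtract
$(n-1)/2$}, and call the resulting numbers $\alpha_1,\ldots,\alpha_\mu$ the spectral numbers. Thus
$$\Sp(f):=[\alpha_1]+\cdots+[\alpha_\mu]\in\Z[\Q]$$
is invariant under $\alpha\mapsto-\alpha$, the eigenvalues of the monodromy are
$(-1)^{n+1}e^{2\pi i\alpha_j}$, and
\begin{equation}\label{sp}
s_p=\#\{j \mid -\tfrac12<\alpha_j+p-\tfrac n2\leq\tfrac12\}.
\end{equation}
The spectrum has the following properties.
\begin{itemize}
\item It is constant in connected families with constant Milnor number \cite{V82,Ste85}.
\item (Thom--Sebastiani) If $f\oplus g$ is the sum in separate variables, then
$\Sp(f\oplus g)=\Sp(f)\Sp(g)$ in the group ring \cite{V81,SS85}. For $d\geq 2$ we put
$$L_d:=\Sp(x^d)=\sum_{j=1}^{d-1}\left[\frac jd-\frac12\right].$$
As $L_2=1$, adding a square does not change the spectrum. A semi-quasi-homogeneous plane curve
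singularity with weights $1/a,1/b$, where $a$ and $b$ are integers, has spectrum $L_aL_b$.
\item Let $g(u,v)$ be convenient and non-degenerate for its Newton polygon, and let $\nu$ be the
homogeneous function of degree one on the positive quadrant which equals $1$ on the polygon.
Then the negative spectral numbers of $g$ are the $\nu(i,j)-1$, for positive integers $i,j$ with
$\nu(i,j)<1$. See \cite{Ste77,MS88}.
\end{itemize}

\subsection*{The signature}
Let $n$ be even and put $\chi(x)=\mathrm{sign}(\cos\pi x)$. The eigenvalue $1$ of the monodromy
corresponds to the spectral numbers in $\frac12+\Z$. By Steenbrink's signature formula
\cite[(4.11)]{Ste77}, each of the other spectral numbers $\alpha$ contributes
$(-1)^{n/2}\chi(\alpha)$ to $\sigma$. Hence
\begin{equation}\label{sig}
\Bigl|(-1)^{n/2}\sigma-\sum_j\chi(\alpha_j)\Bigr|\leq\#\{j\mid\alpha_j\in\tfrac12+\Z\}.
\end{equation}

\subsection*{Limit distributions}
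We regard $[\alpha]$ as the Dirac measure at $\alpha$. All products and powers of measures are
convolutions. A \emph{test function} is a bounded even function $\phi:\R\to\R$ whose
discontinuities form a locally finite set. For symmetric measures $P,Q$ with compact support we put
$$\langle\phi,P\rangle=\int\phi\,dP,\qquad (\phi\ast P)(x)=\int\phi(x+y)\,dP(y),$$
so that $\langle\phi\ast P,Q\rangle=\langle\phi,PQ\rangle$.

By $P_j\to P$ we mean weak convergence of positive measures supported in a fixed interval. It is
compatible with products. If $P$ has no atoms, then
$\langle\phi,P_j\rangle\to\langle\phi,P\rangle$ for every test function $\phi$. Let $U$ be Lebesgue
measure on $[-\frac12,\frac12]$. Then $L_d/d\to U$, and $U^{n+1}$ is the limit distribution of
K.~Saito \cite{Sa83}.

The next lemma allows us to add spectra, at the price of a factor $U$.
\begin{lemma}\label{series}
Let $g_1,\ldots,g_s$ be singularities. There is a sequence of singularities $f_M$ of a fixed
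dimension such that
$$\Sp(f_M)/M\to U\cdot(\Sp(g_1)+\cdots+\Sp(g_s))\qquad(M\to\infty).$$
\end{lemma}
{\em Proof } After adding squares, all $g_i$ have the same number $n\geq2$ of variables. By finite
determinacy and Bertini's theorem there is a hypersurface $V(f)\subset\PP^n$ of large degree whose
singularities are exactly $g_1,\ldots,g_s$. The critical locus of $f$ in $\C^{n+1}$ consists of $s$
lines, with transversal singularities $g_i$. Let $\ell$ be a general linear form. Steenbrink's
formula \cite{Ste89}, proved by M.~Saito \cite{MS91}, states that for $M\gg0$ the germ
$f_M=f+\ell^M$ is a singularity with
$$\Sp(f_M)=P+\sum_\alpha\sum_{j=0}^{M-1}\left[\alpha-\frac12+\frac{\beta_\alpha+j}{M}\right].$$
Here $\alpha$ runs over the spectral numbers of all $g_i$, and $P\in\Z[\Q]$ and
$\beta_\alpha\in[0,1]$ do not depend on $M$. Now divide by $M$.
QED

\section{A formula for the spectrum}
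Fix an even number $m\geq2$, an integer $d\geq2$ and a polynomial $g(t,y)$ on $\C\times\C^k$ which
vanishes at the origin together with its differential. For $c\in\C$ put
$$g_c=g+ct^d.$$
We call a polynomial $h(x,t)$ on $\C^m\times\C$ \emph{admissible} if
\begin{itemize}
\item it is weighted homogeneous of degree $d$, where $t$ has weight $1$ and the $x_i$ have
positive integral weights $w_i<d$;
\item $h(x,0)$ has an isolated critical point at the origin;
\item all critical points $\xi_j$ of $h(x,1)$ are non-degenerate.
\end{itemize}
We write $c_j=h(\xi_j,1)$. These critical values need not be distinct.

\begin{theorem}\label{formula}
Let $h$ be admissible and homogeneous, and suppose that each $g_{c_j}$ has an isolated critical
point at the origin. Then so does $h(x,t)+g(t,y)$, and for general $c\in\C$
$$\Sp(h+g)=L_d^m\,\Sp(g_c)+\sum_j\bigl(\Sp(g_{c_j})-\Sp(g_c)\bigr).$$
\end{theorem}
For $g=t^M$ with $M>d$ this is the known formula for a Yomdin singularity with nodal tangent cone
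\cite{Ste89,MS91}. If $k=0$, then $h+g$ is a composed singularity of the kind studied by N\'emethi
\cite{N95} and by N\'emethi and Steenbrink \cite{NS}. For us it is essential that $g$ may involve
further variables in an arbitrary way.

We first compute the spectrum of $h+g_c$ for general $c$, and then its jumps.

\begin{lemma}\label{general}
Under the hypotheses of Theorem \ref{formula}, the critical point of $h+g$ at the origin is
isolated, and $\Sp(h+g_c)=L_d^m\,\Sp(g_c)$ for general $c$.
\end{lemma}
{\em Proof } For $\lambda,c\in\C$ put $f_{\lambda,c}=h(x,\lambda t)+g_c$. The equations
$\partial f_{\lambda,c}/\partial x_i=0$ define $\Gamma\times\C^k$, where $\Gamma\subset\C^{m+1}$
is a complete intersection curve, because it meets $t=0$ in the origin only. The cycle of $\Gamma$
is the sum of the $(d-1)^m$ lines $x=\lambda t\xi_j$, which coincide if $\lambda=0$. By Euler's
relation, the remaining partial derivatives of $f_{\lambda,c}$ restrict on the $j$-th component to
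those of $g_{c+\lambda^dc_j}$. As $\Gamma\times\C^k$ is Cohen--Macaulay, we get
$$\mu(f_{\lambda,c})=\sum_j\mu(g_{c+\lambda^dc_j}).$$
In particular $\mu(h+g)$ is finite.

Outside a finite set $\Sigma\subset\C$ the number $\mu(g_c)$ is finite and constant. So
$\Sp(f_{\lambda,c})$ is constant on the connected open subset of $\C^2$ where no
$c+\lambda^dc_j$ lies in $\Sigma$. For general $c$ this set contains $(1,c)$ and $(0,c)$.
Finally $f_{0,c}=h(x,0)\oplus g_c$ and $\Sp(h(x,0))=L_d^m$.
QED

\begin{lemma}\label{local}
There is a function $J:\C\to\Z[\Q]$, depending only on $g$, $d$ and $m$, such that for each
admissible $h$ the element
$$\Sp(h+g_c)-\sum_jJ(c+c_j)$$
is the same for all $c$ for which $h+g_c$ has an isolated critical point at the origin.
\end{lemma}
{\em Proof } We use mixed Hodge modules \cite{MS90}. Nearby cycles $\psi$ are normalized so that
the stalks of $\psi_f\Q$ give the cohomology of the Milnor fibres. To a mixed Hodge structure with
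an automorphism $T_s$ of finite order one attaches its Hodge spectrum $\hsp\in\Z[\Q]$, which records
the dimensions of $\mathrm{Gr}_F^p$ of the eigenspaces. It is additive, and we extend it to
complexes by alternating sums. We normalize it, by a fixed sign and translation, so that
$\hsp((\psi_f\Q)_0)-\Sp(f)$ is the same for all singularities $f$ in $m+1+k$ variables.

\emph{Step 1: blowing up.} Let $W\to\C^{m+1}$ be the weighted blowing up of the origin in
$(x,t)$-space, with exceptional divisor $Z=\PP(w_1,\ldots,w_m,1)$. Put $Y=W\times\C^k$ and identify
$Z$ with $Z\times\{0\}$, the fibre of $Y\to\C^{m+1+k}$ over the origin. Let $\calM$ be the
extension by zero to $Y$ of the constant sheaf on the complement of $Z\times\C^k$. Put
$G_c=h+g_c$ and
$$\mathcal{A}_c=(\psi_{G_c}\calM)|_Z.$$
Nearby cycles commute with proper direct images, so
$$\hsp\,H^\ast(Z,\mathcal{A}_c)=\hsp((\psi_{G_c}\Q)_0)-\hsp((\psi_{g(0,y)}\Q_{\C^k})_0).$$
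The last term does not involve $c$. Hence it suffices to prove the lemma with
$\hsp\,H^\ast(Z,\mathcal{A}_c)$ in place of $\Sp(h+g_c)$.

\emph{Step 2: the family.} Let $\gamma$ be the coordinate on $\C$. Consider the function
$G=h+g+\gamma t^d$ on $Y\times\C$, pull back $\calM$, and put
$$\calK=(\psi_G\calM)|_{Z\times\C},\qquad \mathcal{B}_c=\psi_{\gamma-c}\calK.$$
On both we let $T_s$ be the semisimple part of the monodromy of $G$. As the projection
$p:Z\times\C\to\C$ is proper, $H^i(Z,\mathcal{B}_c)$ is the limit at $c$ of the variation of mixed
Hodge structure which $R^ip_\ast\calK$ defines on a Zariski open subset of $\C$. Passing to the
limit preserves the dimensions of $\mathrm{Gr}_F$ of the eigenspaces of $T_s$. So
$\hsp\,H^\ast(Z,\mathcal{B}_c)$ does not depend on $c$.

Specialization and base change give natural morphisms, commuting with $T_s$:
\begin{equation}\label{compare}
\mathcal{B}_c\longleftarrow\calK|_{Z\times\{c\}}\longrightarrow\mathcal{A}_c.
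\end{equation}
Let $z\in Z$ be a point where some $h_i=\partial h/\partial x_i$ does not vanish. It lies in the
chart of $W$ whose coordinate ring is the part of degree $\geq0$ of $\C[x,t,1/h_i]$, and there the
ideal of $Z$ is the part of positive degree. The derivation $(t^d/h_i)\,\partial/\partial x_i$ has
degree zero, so it preserves both. Hence the vector field
$$\frac{\partial}{\partial\gamma}-\frac{t^d}{h_i}\,\frac{\partial}{\partial x_i}$$
is holomorphic near $(z,c)$ and tangent to the exceptional divisor. It annihilates $y$ and $G$.
Its flow trivializes $Y\times\C$ locally over the $\gamma$-line, together with $Z\times\C$, $\calM$
and $G$. Therefore both morphisms in (\ref{compare}) are isomorphisms at $z$.

\emph{Step 3: the local terms.} As $h(x,0)$ has an isolated critical point, the only remaining
points of $Z$ are the $z_j=(\xi_j:1)$. On their complement $\mathcal{A}_c$ and $\mathcal{B}_c$ have
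the same cohomology with compact supports. So
\begin{equation}\label{sum}
\hsp\,H^\ast(Z,\mathcal{A}_c)-\hsp\,H^\ast(Z,\mathcal{B}_c)
=\sum_j\bigl(\hsp(\mathcal{A}_{c,z_j})-\hsp(\mathcal{B}_{c,z_j})\bigr).
\end{equation}
Near $z_j$ the space $W$ is smooth, with coordinates $t$ and $x_i/t^{w_i}$. By the Morse lemma we
can replace the latter by \'etale local coordinates $\eta_i$, centred at $\xi_j$, in which
$$G=t^d(\eta_1^2+\cdots+\eta_m^2+\gamma+c_j)+g(t,y).$$
Here $\calM$ is the extension by zero from $t\neq0$, and $Z\times\C$ is given by $t=y=0$. With
$\gamma+c_j$ as a new coordinate, these data involve neither $h$ nor $j$. So the $j$-th term of
(\ref{sum}) has the form $J(c+c_j)$, for a function $J$ which depends only on $g$, $d$ and $m$.
QED

\vspace{4mm}\noindent
{\em Proof of Theorem \ref{formula} } The quadratic form $x_1x_2+\cdots+x_{m-1}x_m$ is admissible
for the weights $1,d-1,\ldots,1,d-1$. It has one critical point, with value $0$, and adding it does
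not change the spectrum. So Lemma \ref{local} shows that $J(c)-\Sp(g_c)$ is the same for all $c$
for which $g_c$ has an isolated critical point. Applying the lemma to the given $h$, we find for
general $c$
$$\Sp(h+g)-\Sp(h+g_c)=\sum_j\bigl(\Sp(g_{c_j})-\Sp(g_{c+c_j})\bigr).$$
Here $\Sp(g_{c+c_j})=\Sp(g_c)$, and Lemma \ref{general} gives $\Sp(h+g_c)$.
QED

\vspace{4mm}\noindent {\bf Example }
Let $h=tx_1x_2+x_1^3+x_2^3$ and $g=ty^2+t^4$. One of the four $c_j$ is zero. The germ $g$ is of
type $D_5$, and $g_c$ is of type $D_4$ for $c\neq0$. So
$\Sp(h+g)=L_3^4+\Sp(D_5)-\Sp(D_4)$.

\section{Chebyshev polynomials}
We now apply the formula to the hypersurfaces with many nodes found by Chmutov, see
\cite{AGV,C}. Let $d=10e$ with $e\geq1$. The polynomial $T_d$, defined by
$T_d(\cos\theta)=\cos d\theta$, has $d-1$ non-degenerate critical points. Of these, $d/2$ have
value $-1$ and $d/2-1$ have value $1$. Hence for even $m\geq 2$ the form
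$$h_m(x,t)=\sum_{i=1}^mt^dT_d(x_i/t)$$
is admissible, all its $c_j$ are integers, and the number of $j$ with $c_j=0$ is
$$\delta_m=\binom{m}{m/2}\Bigl(\frac d2\Bigr)^{m/2}\Bigl(\frac d2-1\Bigr)^{m/2}.$$
We put
$$\kappa_m=\lim_{e\to\infty}\frac{\delta_m}{d^m}=2^{-m}\binom{m}{m/2}.$$
By Stirling's formula $\kappa_m^2\sim2/(\pi m)$ as $m\to\infty$.

We couple two such forms by means of the plane curve singularity
$$g(u,v)=u^{15e}+u^{6e}v^{6e}+v^{15e}.$$

\begin{lemma}\label{curves}
For integers $a,b$ the germ $g_{a,b}=g+au^d+bv^d$ is a singularity. Its spectrum is $L_d^2$ if
$ab\neq0$, and $L_dL_{15e}$ if exactly one of $a,b$ is zero. Moreover
$\Sp(g)/d^2\to\frac95U^2$ as $e\to\infty$.
\end{lemma}
{\em Proof } If $ab\neq0$, the terms of lowest degree are $au^d+bv^d$. If $a=0\neq b$, the terms of
lowest degree for the weights $1/(15e)$, $1/(10e)$ are
$$u^{15e}+u^{6e}v^{6e}+bv^{10e}=u^{15e}(1+z^3+bz^5),\qquad z=v^{2e}/u^{3e}.$$
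A multiple root of the quintic satisfies $z^2=-3/(5b)$ and $z^3=-5/2$, which forces
$b^3=-108/3125$. So for integral $b$ the germ is semi-quasi-homogeneous with these weights. The
case $b=0\neq a$ is symmetric.

The germ $g$ is convenient and non-degenerate. The area under its Newton polygon is
$90e^2=\frac{9}{10}d^2$, and Kouchnirenko's formula gives $\mu(g)=\frac95d^2-3d+1$. For
$0\leq r<1$ the number of spectral numbers $\leq r-1$ is $\frac{9}{10}r^2d^2+O(d)$, whereas $U^2$
gives the interval $[-1,r-1]$ the mass $r^2/2$. The limit follows by symmetry. (It is also a special
case of \cite{AS}.)
QED

\begin{theorem}\label{limit}
For even $l,m\geq2$ the polynomial
$$f_{l,m,e}=h_l(x,u)+h_m(y,v)+g(u,v)$$
in $l+m+2$ variables has an isolated critical point at the origin, and as $e\to\infty$
$$\frac{\Sp(f_{l,m,e})}{d^{\,l+m+2}}\to
U^{l+m+2}+\frac{\kappa_l}{2}\,U^{m+2}+\frac{\kappa_m}{2}\,U^{l+2}
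-\frac{\kappa_l\kappa_m}{5}\,U^2.$$
\end{theorem}
{\em Proof } Put $R_m=L_d^m-\delta_m$. Fix an integer $a$. By Lemma \ref{curves} the spectrum of
$g_{a,b}$ is the same for all non-zero integers $b$, so this is also its value for general $b$.
Theorem \ref{formula} with $t=v$ shows that $h_m(y,v)+g_{a,0}$ is a singularity with spectrum
$$R_m\Sp(g_{a,1})+\delta_m\Sp(g_{a,0}).$$
This in turn is the same for all non-zero integers $a$. So Theorem \ref{formula} with $t=u$,
applied to $h_l$ and $h_m+g$, gives
$$\Sp(f_{l,m,e})=R_lR_mL_d^2+(\delta_lR_m+\delta_mR_l)L_dL_{15e}+\delta_l\delta_m\Sp(g).$$
After division by $d^{\,l+m+2}$ this tends to $U^2$ times
$$(U^l-\kappa_l)(U^m-\kappa_m)+\tfrac32\kappa_l(U^m-\kappa_m)+\tfrac32\kappa_m(U^l-\kappa_l)
+\tfrac95\kappa_l\kappa_m.$$
It remains to expand; the coefficient of $\kappa_l\kappa_m$ is $1-3+\frac95=-\frac15$.
QED

\section{Oscillating invariants}
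We call a test function $\phi$ \emph{oscillating} if it is the third derivative, in the sense of
distributions, of a bounded function. There are two basic examples.
\begin{itemize}
\item A periodic test function of mean zero. It has periodic primitives of all orders.
\item A compactly supported test function of integral zero. It has an odd primitive with compact
support, hence a second primitive with compact support, hence a bounded third primitive.
\end{itemize}
If $\phi$ is oscillating, then so are $\phi\ast U$ and $\phi\ast\Sp(f)$, and the former is
continuous.

\begin{theorem}\label{main}
Let $\phi_1,\ldots,\phi_r$ be oscillating test functions, and for a singularity $f$ put
$$\Phi(f)=\bigl(\langle\phi_1,\Sp(f)\rangle,\ldots,\langle\phi_r,\Sp(f)\rangle\bigr)\in\R^r.$$
Then the following two conditions are equivalent:
\begin{enumerate}
\item no non-trivial linear combination $\phi$ of the $\phi_i$ satisfies $\phi(x+1)=\phi(x)$ for
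almost all $x$;
\item for every non-empty open cone in $\R^r$ there is a sequence of singularities $f_M$ of a fixed
dimension, with $\mu(f_M)\to\infty$, such that $\Phi(f_M)/\mu(f_M)$ converges to a point of the cone.
\end{enumerate}
\end{theorem}
By adding squares, the dimension in 2 can be made equal to any sufficiently large number. For the
proof we need two lemmas. The first says that an oscillating function hardly sees the positive
terms in Theorem \ref{limit}.

\begin{lemma}\label{damping}
If $\phi$ is oscillating, then $\langle\phi,U^j\rangle=O(j^{-3/2})$ as $j\to\infty$.
\end{lemma}
{\em Proof } Let $q=\lfloor j/3\rfloor\geq2$ and let $\rho$ be the density of $U^q$. It is
Lipschitz, even, and non-increasing on $[0,\infty)$. Hence
$$\int|\rho'|=2\rho(0)=\frac2\pi\int_{\R}\Bigl(\frac{\sin x}{x}\Bigr)^q\,dx=O(q^{-1/2}).$$
If $\phi=\omega'''$ with $\omega$ bounded, then $\phi\ast U^{3q}$ is the convolution of $\omega$
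with three copies of $\rho'$. So it is uniformly $O(q^{-3/2})$, and we integrate it against
$U^{j-3q}$.
QED

\begin{lemma}\label{span}
Let $A\subset\Q[\Q]$ be the subalgebra generated by all $L_d$. If $\theta$ is a continuous test
function with $\langle\theta,P\rangle=0$ for all $P\in A$, then $\theta(x+1)=\theta(x)$ for all $x$.
\end{lemma}
{\em Proof } The algebra $A$ contains
$$C=[\tfrac12]+[-\tfrac12]=L_3^3-3L_3\quad\mbox{and}\quad D=[1]-2+[-1]=C^2-4.$$
Fix $d\geq2$ and put $w=[\frac1{2d}]$ and $z=(w-w^{-1})^2$. The ring $\Q[z]$ is spanned by the
elements $[a]+[-a]$ with $a\in\frac1d\Z$. From $L_d=(w^{d-1}-w^{1-d})/(w-w^{-1})$ we obtain
$$B:=\left(\frac{w^d-w^{-d}}{w-w^{-1}}\right)^2=L_d^2+CL_d+1\in A,\qquad zB=D.$$
Now $B=z^{d-1}+\sum_{i\leq d-2}b_iz^i$ with $b_i\in\Z$. Multiplication by $B^{d-2}$ gives
$$zD^{d-2}=B^{d-1}-\sum_{i\leq d-2}b_iD^iB^{d-2-i}\in A.$$
As $D$ is monic of degree $d$ in $z$, the elements $1,z,\ldots,z^{d-1}$ generate $\Q[z]$ as a
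$\Q[D]$-module. So $D^N\Q[z]\subset A$ for $N=d^2$.

It follows that the even function $\theta\ast D^N$ vanishes on $\frac1d\Z$. This function is the
$2N$-th difference of $\theta$ with step one. So for $a\in\frac1d\Z$ the restriction of $\theta$ to
$a+\Z$ is a polynomial, which is constant because it is bounded. As $d$ is arbitrary and $\theta$
is continuous, we are done.
QED

\begin{proposition}\label{positive}
Let $\phi$ be a continuous oscillating test function such that $\langle\phi,\Sp(f)\rangle\geq0$
for all singularities $f$. Then $\phi\ast U^2$ has period one.
\end{proposition}
{\em Proof } Fix a singularity $f_0$ and put $\phi_0=\phi\ast\Sp(f_0)$. This function is
oscillating, and
$$\langle\phi_0,\Sp(f)\rangle=\langle\phi,\Sp(f_0\oplus f)\rangle\geq0$$
for all $f$. Taking $f=u^d+v^d$ with $d\to\infty$, we get $\langle\phi_0,U^2\rangle\geq0$. Taking
$f=f_{m,m,e}$ with $e\to\infty$, we get from Theorem \ref{limit} and Lemma \ref{damping}
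$$\frac{\kappa_m^2}{5}\,\langle\phi_0,U^2\rangle\leq
\langle\phi_0,U^{2m+2}\rangle+\kappa_m\langle\phi_0,U^{m+2}\rangle=O(m^{-3/2}).$$
Since $\kappa_m^2\sim2/(\pi m)$, letting $m\to\infty$ gives $\langle\phi_0,U^2\rangle\leq0$.

So $\langle\phi\ast U^2,\Sp(f_0)\rangle=0$ for every singularity $f_0$. Every product of elements
$L_d$ is the spectrum of a singularity, so Lemma \ref{span} applies.
QED

\vspace{4mm}\noindent
{\em Proof of Theorem \ref{main} } Assume 1. For a singularity $g$ let $\Psi(g)\in\R^r$ have the
coordinates $\langle\phi_i\ast U,\Sp(g)\rangle$. Suppose that all $\Psi(g)$ lie in a closed
half-space bounded by a hyperplane through $0$. Then Proposition \ref{positive} applies to
$\phi\ast U$, for a non-trivial linear combination $\phi$ of the $\phi_i$. So $\phi\ast U^3$ has
period one. Its third derivative is the third difference of $\phi$ with step one. Hence the fourth
difference of $\phi$ vanishes almost everywhere. Thus $\phi$ is a bounded polynomial, hence a
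constant, on almost every coset of $\Z$. This contradicts 1.

Therefore the convex cone generated by the $\Psi(g)$ is all of $\R^r$. Approximating by rational
coefficients and clearing denominators, we find singularities $g_1,\ldots,g_s$, possibly with
repetitions, such that $\Psi(g_1)+\cdots+\Psi(g_s)$ lies in the given open cone. The limit measure
in Lemma \ref{series} has no atoms, so the sequence $f_M$ of that lemma satisfies
$$\Phi(f_M)/M\to\sum_i\Psi(g_i),\qquad\mu(f_M)/M\to\sum_i\mu(g_i).$$
This proves 2.

Conversely, suppose that a non-trivial combination $\phi$ has period one almost everywhere. Its
mean is zero, because it is oscillating. Let $f_M$ be singularities of a fixed dimension $n$ with
$\mu(f_M)\to\infty$. After passing to a subsequence, $\Sp(f_M)/\mu(f_M)\to P$ for a probability
measure $P$. By Denef and Loeser \cite{DL}, for $j\geq1$ the Lefschetz number of the $j$-th power of
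the monodromy of $f$ is the Euler characteristic of the space of $j$-jets of arcs $\zeta(t)$ at the
origin with $f(\zeta(t))\equiv t^j \bmod t^{j+1}$. This space is defined by $j$ equations of degree
at most $j$ in $\C^{j(n+1)}$, so the Lefschetz number is bounded in terms of $j$ and $n$. Hence
$\int e^{2\pi ijx}\,dP=0$ for all $j\geq1$, and the image of $P$ in $\R/\Z$ is Lebesgue measure.
Then $P$ is absolutely continuous and $\langle\phi,P\rangle=0$. So all limits of
$\Phi(f_M)/\mu(f_M)$ lie in one hyperplane, and 2 fails.
QED

\vspace{4mm}\noindent {\bf Example }
Functions of period one can indeed give invariants of constant sign. A'Campo's theorem \cite{A}
that the Lefschetz number of the monodromy vanishes says that $\sum_j\cos2\pi\alpha_j=1$ for every
singularity.

\section{Application to the Milnor fibre}
We can now answer the two questions of the introduction. For the signature we use
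Theorem \ref{limit} directly, in order to control the dimension.

\begin{theorem}\label{signature}
Let $n\geq16$ be even. For all sufficiently large $e$ the $n$-dimensional singularity
$f_{6,8,e}+z_1^2+\cdots+z_{n-15}^2$ satisfies
$$(-1)^{n/2}\sigma<-\frac{\mu}{2500}.$$
In particular the signature of its Milnor fibre is positive if $n\equiv2 \bmod 4$.
\end{theorem}
{\em Proof } We have the Fourier expansion
$$\chi(x)=\frac4\pi\sum_{q\geq0}\frac{(-1)^q}{2q+1}\cos\bigl((2q+1)\pi x\bigr),$$
and the integral of $\cos\lambda x$ against $U^j$ is $(2\sin(\lambda/2)/\lambda)^j$. So for even
$j\geq2$
$$E_j:=\langle\chi,U^j\rangle=2\sum_{q\geq0}(-1)^q\left(\frac{2}{(2q+1)\pi}\right)^{j+1},$$
which is the coefficient of $z^j$ in $1/\cos z$. Thus
$$E_2=\frac12,\quad E_8=\frac{1385}{8!},\quad E_{10}=\frac{50521}{10!},\quad
E_{16}<2\Bigl(\frac2\pi\Bigr)^{17}<0.001.$$
Moreover $\kappa_6=\frac5{16}$ and $\kappa_8=\frac{35}{128}$. The limit in Theorem \ref{limit} has
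no atoms, so the right hand side of (\ref{sig}) is $o(d^{16})$. We conclude that
\begin{eqnarray*}
\lim_{e\to\infty}\frac{(-1)^{n/2}\sigma}{d^{16}}
&=&E_{16}+\frac5{32}E_{10}+\frac{35}{256}E_8-\frac{35}{2048}E_2\\
&<&0.001+0.0022+0.0047-0.0085\ =\ -0.0006.
\end{eqnarray*}
On the other hand $\mu/d^{16}$ tends to $1+\frac5{32}+\frac{35}{256}-\frac{35}{2048}<1.3$.
QED

\begin{theorem}\label{hodge}
Let $r\geq1$ and let $\pi$ be a permutation of $\{0,\ldots,r\}$. For every sufficiently large $p$
there is a singularity of dimension $2p$ with
$$s_{p+\pi(0)}<s_{p+\pi(1)}<\cdots<s_{p+\pi(r)}.$$
In particular the Hodge numbers of a Milnor fibre need not be unimodal, and they can have
arbitrarily many strict local maxima.
\end{theorem}
{\em Proof } Let $I_i$ be the indicator function of $(-i-\frac12,-i+\frac12]$, and for
$1\leq i\leq r$ let $\phi_i$ be the even part of $I_i-I_0$. By (\ref{sp}) and the symmetry of the
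spectrum, a singularity $f$ of dimension $2p$ has
$$\langle\phi_i,\Sp(f)\rangle=s_{p+i}-s_p.$$
The $\phi_i$ have compact support and integral zero, so they are oscillating. A non-trivial linear
combination of them has compact support and is non-zero on an interval, so it is not periodic.
Now apply Theorem \ref{main} to the open cone defined by the required inequalities.
QED

\vspace{4mm}\noindent {\bf Example }
The singularity $f_{m,m,e}+z^2$ has dimension $2p$ with $p=m+1$. As
$\langle\phi_1,U^2\rangle=\frac18-\frac34$, Theorem \ref{limit} and Lemma \ref{damping} give
$$\lim_{e\to\infty}\frac{s_{p\pm1}-s_p}{d^{\,2m+2}}=\frac{\kappa_m^2}{8}+O(m^{-3/2}).$$
So for large $m$, and $e$ large with respect to $m$, the middle Hodge number is smaller than both
of its neighbours.

\vspace{4mm}\noindent
Finally we consider the characteristic function whose zeros were studied by K.~Saito \cite{Sa83}.
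Up to a nowhere vanishing factor it is
$$c_f(\lambda)=\sum_j\cos(2\pi\lambda\alpha_j).$$
For a quasi-homogeneous singularity of degree one with weights $w_i\in(0,1)$ it equals
$\prod_i\sin(\pi\lambda(1-w_i))/\sin(\pi\lambda w_i)$, which is positive for $0<\lambda\leq1$.

\begin{corollary}
At finitely many distinct non-integral numbers $\lambda_i>0$ the signs of $c_f(\lambda_i)$ can be
prescribed arbitrarily. In particular the functions $c_f$ have real zeros arbitrarily close to $0$.
\end{corollary}
Indeed, the functions $\cos(2\pi\lambda_ix)$ satisfy condition 1 of Theorem \ref{main}, and
$c_f(0)=\mu>0$.

\vspace{4mm}\noindent {\bf Remark }
Our results do not decide the conjectures of Eriksson and Freixas i Montplet \cite{EF}. Those
compare $\Sp(f)/\mu$ with $U^{n+1}$ by means of functions which are not oscillating.

\vspace{4mm}\noindent {\bf Question }
What is the smallest even dimension in which $(-1)^{n/2}\sigma$ can be negative? By \cite{KoN} and
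Theorem \ref{signature} it lies between $4$ and $16$. For $n=4$ formula (\ref{sig}) gives
$\sigma\geq\mu-4(s_3+s_4)$, so the inequality $s_3+s_4<\frac{27}{120}\mu$ conjectured in \cite{EF}
would exclude this case.

\begin{thebibliography}{999999}
\bibitem{A} N.~A'Campo, Le nombre de Lefschetz d'une monodromie,
{\sl Indag.~Math.} {\bf 35} (1973), 113--118.

\bibitem{AS} P.~Almir\'on, M.~Schulze, Limit spectral distribution for non-degenerate hypersurface
singularities. arXiv:2012.06360.

\bibitem{AGV} V.I.~Arnold, S.M.~Gusein-Zade, A.N.~Varchenko, Singularities of Differentiable Maps,
Vol.~II. Birkh\"auser, Boston 1988.

\bibitem{BKL} E.~Becerra, L.~Katzarkov, E.~Lupercio, The geometry of spectral variance.
arXiv:2612.15244.

\bibitem{C} S.V.~Chmutov, Examples of projective surfaces with many singularities,
{\sl J.~Algebraic Geom.} {\bf 1} (1992), 191--196.

\bibitem{DL} J.~Denef, F.~Loeser, Lefschetz numbers of iterates of the monodromy and truncated arcs,
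{\sl Topology} {\bf 41} (2002), 1031--1040.

\bibitem{Du78} A.H.~Durfee, The signature of smoothings of complex surface singularities,
{\sl Math.~Ann.} {\bf 232} (1978), 85--98.

\bibitem{EF} D.~Eriksson, G.~Freixas i Montplet, Spectrum of singularities, analytic torsion and
Calabi--Yau degenerations. arXiv:2609.12849.

\bibitem{H} C.~Hertling, Frobenius manifolds and variance of the spectral numbers.
In: {\sl New Developments in Singularity Theory}, Kluwer Academic Publishers 2001, 235--255.

\bibitem{KeN} D.~Kerner, A.~N\'emethi, The Milnor fibre signature is not semi-continuous,
{\sl Contemp.~Math.} {\bf 538} (2011), 369--376.

\bibitem{KoN} J.~Koll\'ar, A.~N\'emethi, Durfee's conjecture on the signature of smoothings of surface
singularities (with an appendix by T.~de Fernex),
{\sl Ann.~Sci.~\'Ec.~Norm.~Sup\'er.} {\bf 50} (2017), 787--798.

\bibitem{N95} A.~N\'emethi, The equivariant signature of hypersurface singularities and eta-invariant,
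{\sl Topology} {\bf 34} (1995), 243--259.

\bibitem{NS} A.~N\'emethi, J.H.M.~Steenbrink, Spectral pairs, mixed Hodge modules, and series of plane
curve singularities, {\sl New York J.~Math.} {\bf 1} (1995), 149--177.

\bibitem{Sa83} K.~Saito, The zeroes of characteristic function $\chi_f$ for the exponents of a
hypersurface isolated singular point, {\sl Adv.~Stud.~Pure Math.} {\bf 1} (1983), 195--217.

\bibitem{MS88} M.~Saito, Exponents and Newton polyhedra of isolated hypersurface singularities,
{\sl Math.~Ann.} {\bf 281} (1988), 411--417.

\bibitem{MS90} M.~Saito, Mixed Hodge modules, {\sl Publ.~RIMS} {\bf 26} (1990), 221--333.

\bibitem{MS91} M.~Saito, On Steenbrink's conjecture, {\sl Math.~Ann.} {\bf 289} (1991), 703--716.

\bibitem{SS85} J.~Scherk, J.H.M.~Steenbrink, On the mixed Hodge structure on the cohomology of the
Milnor fibre, {\sl Math.~Ann.} {\bf 271} (1985), 641--665.

\bibitem{Ste77} J.H.M.~Steenbrink, Mixed Hodge structure on the vanishing cohomology.
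In: {\sl Real and Complex Singularities, Oslo 1976}, Sijthoff-Noordhoff 1977, 525--563.

\bibitem{Ste85} J.H.M.~Steenbrink, Semicontinuity of the singularity spectrum,
{\sl Invent.~math.} {\bf 79} (1985), 557--565.

\bibitem{Ste89} J.H.M.~Steenbrink, The spectrum of hypersurface singularities,
{\sl Ast\'erisque} {\bf 179--180} (1989), 163--184.

\bibitem{Ste06} J.H.M.~Steenbrink, Adjunction conditions for 1-forms on surfaces in projective
three-space. In: {\sl Singularities and Computer Algebra}, London Math.~Soc.~Lecture Note Ser.~324,
Cambridge University Press 2006, 301--314.

\bibitem{V81} A.N.~Varchenko, Asymptotic Hodge structure in the vanishing cohomology,
{\sl Math.~USSR Izv.} {\bf 18} (1982), 469--512.

\bibitem{V82} A.N.~Varchenko, The complex exponent of a singularity does not change along strata
$\mu=\mathrm{const}$, {\sl Funct.~Anal.~Appl.} {\bf 16} (1982), 1--9.

\bibitem{W81} J.~Wahl, Smoothings of normal surface singularities,
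{\sl Topology} {\bf 20} (1981), 219--246.

\bibitem{Y} The generalized Yau geometric conjecture in higher dimensions. Preprint,
arXiv:2612.21717.
\end{thebibliography}
\end{document}
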